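\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\textup{Ric}}
\newcommand{\Tr}{\textup{Tr}}
\newcommand{\can}{\textup{can}}
\newcommand{\loc}{\textup{loc}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\partial}
\newcommand{\ddbar}{\sqrt{-1}\partial\bar\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\tX}{\widetilde X}
\newcommand{\tom}{\widetilde\omega}

\begin{document}

\title[The K\"ahler-Ricci flow on singular minimal models]
{The Gromov-Hausdorff Limit of the K\"ahler-Ricci Flow on Singular Minimal Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

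\begin{abstract}
We determine the long time limit of the weak K\"ahler-Ricci flow on a projective klt pair with semi-ample log canonical divisor. In positive Kodaira dimension, the normalized flow converges in the Gromov-Hausdorff sense to the metric completion of the generalized K\"ahler-Einstein metric on the canonical model. In Kodaira dimension zero, the unnormalized flow converges in the same sense to the singular Ricci-flat metric. This is the convergence predicted by Song and Tian for the last stage of the analytic minimal model program, and it extends the theorem of Lee-Tosatti-Zhang for smooth minimal models. The proof combines the optimal collapsing rate along the fibres, all of which may be singular, with a gradient estimate for the heat equation across the singular set.
\end{abstract}
\maketitle

\section{Introduction}
Let $(X,D)$ be a klt pair, where $X$ is a normal projective variety of dimension $n$ and $D$ is an effective $\Q$-divisor, possibly zero. We assume that $K_X+D$ is semi-ample. For sufficiently divisible $\ell$, a basis $\sigma_0,\dots,\sigma_N$ of sections of $\ell(K_X+D)$ defines a morphism with connected fibres
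\[f:X\to Y\subset\CP^N\]
onto a normal variety $Y$, the canonical model. Put $m=\dim Y$ and $r=n-m$. Until Section \ref{sec:remarks} we assume $m\geq1$. The case $r=0$ is allowed.

Let $\omega_Y=\ell^{-1}\omega_{\textup{FS}}|_Y$ and $\chi=f^*\omega_Y$. On $X^*=X_{\textup{reg}}\setminus\operatorname{Supp}D$, the volume form $\Omega=(\sum_k\sigma_k\otimes\bar\sigma_k)^{1/\ell}$ has finite mass and satisfies $\ddbar\log\Omega=\chi$. Fix a K\"ahler form $\omega_0$ on $X$ and a continuous $\omega_0$-psh function $\vp_0$, and set
\[\hat\omega_t=(1-e^{-t})\chi+e^{-t}\omega_0,\qquad V=\binom nm\int_X\chi^m\wedge\omega_0^r.\]
By Song-Tian \cite{ST17} (see \cite{BG} for this generality), there is a unique continuous function $\vp_t$ on $X^*\times[0,\infty)$ with initial value $\vp_0$ which is bounded on finite time intervals, is smooth for $t>0$, and solves
\begin{equation}\label{MA}
\frac{\p\vp_t}{\p t}=\log\frac{\omega_t^n}{Ve^{-rt}\Omega}-\vp_t,\qquad \omega_t=\hat\omega_t+\ddbar\vp_t>0.
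\end{equation}
The metrics $\omega_t$ satisfy $\p_t\omega_t=-\Ric(\omega_t)-\omega_t$ on $X^*$. They form the {\bf weak normalized K\"ahler-Ricci flow}. We write $d_t$ for the length distance of $(X^*,\omega_t)$.

Fix a log resolution $\pi:\tX\to X$ which is an isomorphism over $X^*$, so that $E=\tX\setminus X^*$ is a simple normal crossing divisor. Choose a nonempty Zariski open set $Y^\circ\subset Y_{\textup{reg}}$ over which $f\circ\pi$ and its restrictions to all strata of $E$ are submersions. Put $X^\circ=X^*\cap f^{-1}(Y^\circ)$. For $y\in Y^\circ$, the fibre $\tX_y$ of $f\circ\pi$ is a connected compact manifold. Its open part $X_y^*=\tX_y\setminus E$ carries a unique Ricci-flat metric $\omega_y=\omega_0+\ddbar\rho_y$ with $\rho_y$ bounded and with volume form proportional to the one induced by $\Omega$, see \cite{EGZ09}.

On $Y$ there is a unique continuous $\omega_Y$-psh solution of
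\begin{equation}\label{base}
\omega_\can^m=\Big(\int_Y\omega_Y^m\Big)e^{\vp_\can}f_*\Omega,\qquad \omega_\can=\omega_Y+\ddbar\vp_\can .
\end{equation}
This is the generalized K\"ahler-Einstein metric of \cite{ST07,ST12}. It is smooth on $Y^\circ$, and $d_\can$ denotes its length distance there. Our main result is the following.

\begin{theorem}\label{main}
Let $(X,D)$ be a projective klt pair with $K_X+D$ semi-ample and $m\geq1$, and let $\omega_t$ be the weak normalized K\"ahler-Ricci flow. Then the metric completions of $(X^*,d_t)$, $t\geq2$, and of $(Y^\circ,d_\can)$ are compact, and
\[\overline{(X^*,d_t)}\longrightarrow\overline{(Y^\circ,d_\can)}\qquad\text{as }t\to\infty\]
in the Gromov-Hausdorff sense. Moreover:
\begin{enumerate}[(i)]
\item for $t\geq2$ we have $\omega_t\geq C_K^{-1}\hat\omega_t$ on $X^*\cap f^{-1}(K)$ for each compact $K\subset Y^\circ$, and $\omega_t\leq C_Z\hat\omega_t$ on each compact $Z\subset X^\circ$;
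\item $\vp_t\to f^*\vp_\can$ and $\p_t\vp_t\to0$ uniformly on $X^*$;
\item $\omega_t\to f^*\omega_\can$ locally uniformly on $X^\circ$, and $e^t\omega_t|_{X_y^*}\to\omega_y$ in $C^\infty_\loc(X_y^*)$ for each $y\in Y^\circ$.
\end{enumerate}
\end{theorem}

Song and Tian conjectured in \cite{ST17} that the flow on a projective variety of nonnegative Kodaira dimension reaches a minimal model after finitely many surgeries, and then converges in the Gromov-Hausdorff sense to a canonical metric. Theorem \ref{main}, together with Theorem \ref{CY} for $m=0$, proves this last convergence whenever the minimal model satisfies abundance. We identify the limit as a metric space. We do not prove the further expectation that it is homeomorphic to $Y$.

For smooth $X$ and $D=0$ the problem has a long history, surveyed in \cite{To24}. Convergence as currents is due to Song-Tian \cite{ST07,ST12}. Fong-Zhang \cite{FZ} proved the optimal collapsing rate, adapting Tosatti's elliptic argument \cite{To10}. Locally uniform and smooth convergence followed in \cite{TWY} and \cite{HLT}. After partial results in \cite{Wa,STZ,JS,LT}, Lee-Tosatti-Zhang \cite{LTZ} proved Gromov-Hausdorff convergence, and Fong-Liu \cite{FL} gave a second proof. Both proofs use Sz\'ekelyhidi's structure theorem \cite{Sz} for the limit space.

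From dimension three on, however, minimal models are singular in general. In that setting, convergence of currents or of potentials has been obtained in various cases in \cite{SY,EGZ18,GLZ}. We are not aware of a Gromov-Hausdorff convergence theorem for arbitrary klt singularities. There are two obstacles to extending the smooth theory. First, when the general fibre is singular, the potentials $\rho_y$ are not known to depend smoothly on $y$, so the usual semi-Ricci-flat reference metric is unavailable. Second, exceptional divisors of positive discrepancy enter every Bochner formula on $\tX$ with the wrong sign.

Our starting point is the idea of \cite{FZ}: the potential differs from its fibre average by $O(e^{-t})$, and this difference, multiplied by $e^t$, is a barrier for the second order estimate. In Section \ref{sec:rate} we show that this works up to the singularities of the fibres. In Section \ref{sec:conv} we deduce (ii) and (iii) without differentiating $\rho_y$ in $y$. Section \ref{sec:grad} deals with the second obstacle. Once $\p_t\vp_t$ is uniformly small, the complex Hessian of a solution of the heat equation can be bounded in $L^2$ without any curvature term. A logarithmically truncated Bochner formula then gives a sharp gradient bound on all of $X^*$. The distances are compared in Section \ref{sec:proof}, where no structure theory for the limit is needed.

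\section{Some Estimates on the Weak Flow}\label{sec:est}

\noindent{\bf Convention:} $C$ denotes a constant independent of $t$ and of the parameter $\ve$ introduced below. Norms, traces and the Laplacian $\Delta=\Tr\,\ddbar$ refer to the evolving metric, and $\square=\p_t-\Delta$. We put $|\nabla u|=|\p u|$, and scale all distances by the fixed factor for which $|\nabla u|\leq1$ means that $u$ is $1$-Lipschitz. Pull-backs are often omitted. We freely use the fact that products of positive currents with bounded potentials put no mass on proper analytic subsets.

\vspace{0.1in}

Fix a K\"ahler metric $\tom$ on $\tX$. We will use the following two known results.

\begin{enumerate}
\item[(K)] \emph{The uniform Ko{\l}odziej estimate} (\cite{EGZ09}, \cite[Theorem A]{DGG}). Let $\theta$ be a smooth closed semi-positive form with $\int\theta^d>0$ on a compact K\"ahler $d$-fold. Let $\nu$ be a smooth probability volume form with $\int e^{-a(u-\sup u)}\nu\leq A$ for all $\theta$-psh $u$, where $a>0$. If $g\geq0$, $\int g\nu=1$ and $\|g\|_{L^p(\nu)}\leq A$ for some $p>1$, then $(\theta+\ddbar u)^d=(\int\theta^d)g\nu$ has a bounded $\theta$-psh solution. It is unique up to a constant, and $\osc u\leq C(d,p,a,A)$.
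\item[(S)] \emph{The uniform Sobolev inequality} (\cite{GPSS,GT}). Given $p>1$ and $A$, there are $q>1$ and $C$ with the following property. Let $\omega$ be a K\"ahler metric on $\tX$ and $\mu=\omega^n/\int\omega^n$. If $\int\omega\wedge\tom^{n-1}\leq A$ and $\|\mu/\tom^n\|_{L^p(\tom^n)}\leq A$, then all Lipschitz functions $w$ satisfy
\begin{equation}\label{sobolev}
\Big(\int|w|^{2q}d\mu\Big)^{1/q}\leq C\int(|\nabla w|^2_\omega+w^2)\,d\mu.
\end{equation}
\end{enumerate}

We briefly recall why \eqref{base} is solvable. The measure $f_*\Omega$ is smooth and positive on $Y^\circ$. With $J=\Omega/(\chi^m\wedge\tom^r)$, H\"older's inequality on the fibres gives
\[\int_Y(f_*\Omega/\omega_Y^m)^{1+a}\omega_Y^m\leq C\int_{\tX}J^a\Omega<\infty\]
for small $a>0$, as in \cite{ST12}. So there is a unique bounded solution by \cite{EGZ09}, and it is continuous by \cite{DZ,CGZ}. Its smoothness on $Y^\circ$ will be recovered in Proposition \ref{potential}. Note that $\mu_\infty=e^{\vp_\can}\Omega$ is a probability measure.

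Next we regularize the flow. Let $s_i$ be defining sections of the components $E_i$ of $E$, and choose Hermitian metrics on their line bundles, with curvature forms $R_i$. Then $\Omega=\prod|s_i|^{2a_i}\Omega'$, where $\Omega'$ is a smooth volume form on $\tX$ and $a_i>-1$. As $D$ is effective, $a_i>0$ only if $E_i$ is $\pi$-exceptional. For $0<\ve\leq1$ put
\[\hat\omega_t^\ve=\hat\omega_t+\ve e^{-t}\tom,\qquad \Omega_\ve=\prod(|s_i|^2+\ve)^{a_i}\Omega'.\]
The densities of $\Omega_\ve$ are bounded in $L^p$ for some $p>1$. Choose smooth strictly $\hat\omega_0^\ve$-psh functions $\vp_0^\ve$ converging uniformly to $\vp_0$. With these data, \eqref{MA} has a smooth solution $\vp_t^\ve$ on $\tX\times[0,\infty)$. By the a priori estimates and uniqueness which define the weak flow \cite{ST17,BG},
\begin{equation}\label{approx}
\vp^\ve_t\to\vp_t\quad\text{in }C^\infty_\loc(X^*\times(0,\infty))\text{ as }\ve\to0.
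\end{equation}
The metrics $\omega_t^\ve=\hat\omega_t^\ve+\ddbar\vp_t^\ve$ satisfy
\begin{equation}\label{twisted}
\p_t\omega^\ve_t=-\Ric(\omega^\ve_t)-\omega^\ve_t-\Xi_\ve,
\end{equation}
where $\Xi_\ve=\sum a_i\Theta_i$ and $\Theta_i=R_i+\ddbar\log(|s_i|^2+\ve)$.

We integrate against
\[\mu_t=V^{-1}e^{rt}\omega_t^n=e^{\dot\vp_t+\vp_t}\Omega\]
and its analogue $\mu_t^\ve$. Since $\chi^{m+1}=0$, all these measures have mass between $C^{-1}$ and $C$, and $\mu_t(X^*)=1+O(e^{-t})$.

\begin{lemma}\label{zero}
For both $\vp_t^\ve$ and $\vp_t$ we have $|\vp_t|\leq C$, and for $t\geq1$,
\[|\dot\vp_t|\leq C,\qquad \ddot\vp_t\leq C,\qquad \p_t\mu_t\leq C\mu_t.\]
In particular, for $t\geq2$ and $0<h\leq1$,
\begin{equation}\label{taylor}
\frac{\vp_{t+h}-\vp_t}{h}-Ch\leq\dot\vp_t\leq\frac{\vp_t-\vp_{t-h}}{h}+Ch.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat the smooth flows, and we drop the superscript. By Jensen's inequality, the $\Omega_\ve$-average $a(t)$ of $\vp_t$ satisfies $a'+a\leq C$. Since $\vp_t$ is $C\tom$-psh, we get $\sup\vp_t\leq a(t)+C\leq C$.

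Let $T\geq0$. By Yau's theorem and (K), there is a smooth $u_T$ with $|u_T|\leq C$ such that $\hat\omega_T+\ddbar u_T$ is K\"ahler with volume form at least $C^{-1}e^{-rT}\Omega_\ve$. For $t\in[T,T+1]$ we have $\hat\omega_t\geq e^{-1}\hat\omega_T$. Hence $\dot\vp_t+\vp_t\geq-C$ at a spatial minimum of $\vp_t-e^{-1}u_T$, and so $\inf\vp_t\geq e^{T-t}\inf\vp_T-C$. Induction over the integers $T$ gives $\vp_t\geq-C$.

The function $S=\Tr(\Ric+\Xi_\ve)$ satisfies $\square S=|\Ric+\Xi_\ve|^2+S\geq S^2/n+S$, so $S\geq-n/(1-e^{-t})$. Therefore $v=\dot\vp_t+\vp_t$ satisfies $\dot v=-m-S\leq C$ for $t\geq\frac12$. The integrals of $v$ over $[t-\frac12,t]$ and $[t,t+\frac12]$ are bounded, because $\vp_t$ is. This gives $|v|\leq C$ for $t\geq1$, and the remaining claims follow.
\end{proof}

Choose $C_0$ with $R_i\geq-C_0\tom$, and put $\kappa_i=\ve/(|s_i|^2+\ve)$. Then $\Theta_i\geq\kappa_iR_i\geq-C_0\kappa_i\tom$. So $\Xi_\ve$ is bounded above by the semi-positive form
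\[\Xi_\ve^+=\sum_{a_i>0}a_i\Theta_i+C_0\sum_i|a_i|\kappa_i\tom.\]
Let $b_\ve=\Tr_{\omega_t^\ve}\Xi_\ve^+$. This error term has no uniform pointwise bound, but it is small in $L^1$.

\begin{lemma}\label{error}
For each $T\geq1$ we have $\int_T^{T+1}\!\int b_\ve\,d\mu_t^\ve\,dt\to0$ as $\ve\to0$. Also, $\int\gamma\wedge(\omega_T^\ve)^{n-1}\to\int_{X^*}\gamma\wedge\omega_T^{n-1}$ for each smooth $(1,1)$-form $\gamma$ on $\tX$.
\end{lemma}

\begin{proof}
Fix $t$. The mass of $\tom\wedge(\omega_t^\ve)^{n-1}$ tends to $\int\tom\wedge\hat\omega_t^{n-1}$, which equals $\int_{X^*}\tom\wedge\omega_t^{n-1}$ because $\vp_t$ is bounded. By \eqref{approx}, these measures therefore converge in total variation. This proves the second claim. It also gives $\int\kappa_i\tom\wedge(\omega_t^\ve)^{n-1}\to0$, since $0\leq\kappa_i\leq1$ and $\kappa_i\to0$ on $X^*$.

If $a_i>0$, then $E_i$ is contracted by $\pi$, so $\hat\omega_t^{n-1}$ vanishes on $E_i$ and
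\[\int_{\tX}\Theta_i\wedge(\omega_t^\ve)^{n-1}=2\pi\int_{E_i}(\hat\omega_t^\ve)^{n-1}=O(\ve).\]
All these integrals are uniformly bounded, so we can integrate in $t$.
\end{proof}

\begin{lemma}\label{schwarz}
Let $\alpha$ be the pull-back of a multiple of the Fubini-Study metric by a morphism from $X$ to a projective space. Suppose that $T\geq1$ and $\alpha\leq\Lambda\hat\omega_t$ for $t\in[T,T+1]$. Then $\Tr_{\omega_{T+1}}\alpha\leq C(\alpha,\Lambda)$ on $X^*$.
\end{lemma}

\begin{proof}
Along \eqref{twisted}, the parabolic Schwarz calculation of \cite{ST07} gives
\[\square\log(1+\Tr\,\alpha)\leq C_\alpha\Tr\,\alpha+1+b_\ve.\]
We also have $\square\vp_t^\ve=\dot\vp_t^\ve-n+\Tr\,\hat\omega_t^\ve\geq\Lambda^{-1}\Tr\,\alpha-C$. So with $A=\Lambda(C_\alpha+2)$, the function $Q=(t-T)\log(1+\Tr\,\alpha)-A\vp_t^\ve$ satisfies
\[\square Q\leq C_1-\Tr\,\alpha+b_\ve\quad\text{on }\tX\times[T,T+1].\]
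Choose $C_2$, independent of $\ve$ and $T$, so large that $Q\leq C_2$ at time $T$ and that $Q\geq C_2$ implies $\Tr\,\alpha\geq C_1$. Let $G$ be a smooth convex function with $0\leq G'\leq1$ which vanishes exactly on $(-\infty,C_2]$. Then $\square G(Q)\leq b_\ve$, so
\[\frac d{dt}\int G(Q)\,d\mu_t^\ve\leq C\int G(Q)\,d\mu_t^\ve+\int b_\ve\,d\mu_t^\ve.\]
By Gronwall's inequality and Lemma \ref{error}, $\int G(Q)\,d\mu_{T+1}^\ve\to0$. Hence $Q\leq C_2$ on $X^*$ in the limit $\ve\to0$.
\end{proof}

Let $\alpha_0$ be the Fubini-Study form of a projective embedding of $X$. It is comparable to $\omega_0$. Applying the lemma to $\chi$ and to $\alpha_0$, we obtain on $X^*$
\begin{equation}\label{trace}
\Tr_{\omega_t}\chi\leq C\quad(t\geq2),\qquad \Tr_{\omega_t}\alpha_0\leq C(T)\quad(2\leq t\leq T).
\end{equation}

\begin{remark}
The vanishing of such error integrals goes back to Guenancia \cite{Gu}. Lemma \ref{schwarz} is a parabolic counterpart of the strict positivity of K\"ahler-Einstein currents proved in \cite{CCHSTT}. Semi-concavity in time is a basic tool in \cite{GLZ}.
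\end{remark}

We also need the standard cut-off functions. Using equations for $X\setminus X^*$, choose a smooth function $\psi\leq0$ on $X^*$ which tends to $-\infty$ at $X\setminus X^*$ and satisfies $\ddbar\psi\geq-\alpha_0$. Let $G_k$ be smooth and convex, with $G_k=0$ on $(-\infty,-2k]$, $G_k'=1$ on $[-k,\infty)$ and $G_k''\leq2/k$. Then $\zeta_k=G_k'(\psi)$ has compact support in $X^*$, and equals $1$ on any given compact set for large $k$. From $\int\Delta G_k(\psi)\,d\mu_t=0$ we get
\begin{equation}\label{cutoff}
\int|\nabla\zeta_k|^2d\mu_t\leq\frac2k\int G_k''(\psi)|\nabla\psi|^2d\mu_t\leq\frac2k\int\Tr\,\alpha_0\,d\mu_t\to0,
\end{equation}
locally uniformly in $t$. The same construction works on $(Y^\circ,\omega_\can)$.

\begin{lemma}\label{mean}
Let $T\geq2$ and $0<\tau\leq1$.
\begin{enumerate}[(a)]
\item Every $d_T$-ball in $X^*$ of radius $s\leq1$ has $\mu_T$-measure at least $C^{-1}s^{2q/(q-1)}$.
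\item Let $w\geq0$ be locally Lipschitz on $X^*\times[T,T+\tau]$, with $\square w\leq0$ weakly. Suppose that $w$ is bounded, or that $w$ and $|\nabla w|$ lie in $L^2(d\mu_t\,dt)$. Then
\[\sup_{X^*}w(\cdot,T+\tau)\leq C_\tau\|w(\cdot,T)\|_{L^2(\mu_T)},\]
where $C_\tau$ is independent of $T$ and $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{zero}, (S) applies uniformly to $\omega_t^\ve$ for $t\geq1$. So \eqref{sobolev} holds on $(X^*,\omega_t,\mu_t)$ for compactly supported functions. By \eqref{cutoff} and truncation, it holds for all locally Lipschitz functions. Applied to $(s-d_T(x,\cdot))_+$, it gives
\[s^2\mu_T(B(x,s/2))^{1/q}\leq C\mu_T(B(x,s)).\]
Iterating this, and using that the metric is smooth at $x$, we get (a).

In (b), if $w$ is bounded, then testing with $\zeta_k^2w$ shows that $|\nabla w|\in L^2$. So it is enough to treat the second case. Test with $\zeta_k\min(w,L)^{p-1}$, $p\geq2$, multiplied by a cut-off in time if desired. The term containing $\nabla\zeta_k$ is at most $L^{p-1}\|\nabla w\|_{L^2}\|\nabla\zeta_k\|_{L^2}$, which tends to zero. Let $k\to\infty$ and then $L\to\infty$. By monotone convergence, the inequality
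\[\frac d{dt}\int w^pd\mu_t+\frac{4(p-1)}p\int|\nabla w^{p/2}|^2d\mu_t\leq C\int w^pd\mu_t\]
holds in integrated form on every time interval on which $w\in L^p$. The case $p=2$ bounds the space-time $L^2$ norm by $C\|w(\cdot,T)\|_{L^2}$. Moser's iteration with \eqref{sobolev} now gives (b), each step supplying the integrability needed in the next.
\end{proof}

\section{The Collapsing Rate}\label{sec:rate}

We now carry the argument of Fong-Zhang \cite{FZ} over to singular fibres. The number $V_f=\int_{\tX_y}\omega_0^r$ is positive and independent of $y\in Y^\circ$. Define
\[\Phi_t(y)=\frac1{V_f}\int_{\tX_y}\vp_t\,\omega_0^r,\qquad \tilde\vp_t=e^t(\vp_t-\Phi_t).\]
Here $\vp_t$ is extended to $\tX$ as a bounded $\hat\omega_t$-psh function.

\begin{lemma}\label{average}
Let $B\Subset Y^\circ$ be a coordinate ball. Over $B$ and for $t\geq2$, the function $\Phi_t$ is $C\omega_Y$-psh in $y$ and $C$-Lipschitz in $t$, and $|\tilde\vp_t|\leq C$.
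\end{lemma}

\begin{proof}
The Lipschitz bound follows from Lemma \ref{zero}. The function $\vp_t$ is a decreasing limit of smooth $C\tom$-psh functions on $\tX$. Their fibre averages have complex Hessian at least $-CV_f^{-1}f_*(\tom\wedge\omega_0^r)\geq-C\omega_Y$. Hence $\Phi_t$ is $C\omega_Y$-psh.

For the last claim we may assume $r\geq1$. By \eqref{trace} and Lemma \ref{zero},
\[(e^t\omega_t)^r\wedge\chi^m\leq Ce^{rt}\omega_t^n\leq C\Omega.\]
So on $\tX_y$, the bounded $\omega_0$-psh function $\tilde\vp_t$ satisfies
\[(\omega_0+\ddbar\tilde\vp_t)^r\leq C\prod|s_i|^{2a_i}\,\tom^r.\]
Since $E$ has relative normal crossings, these densities are bounded in $L^p$ for some $p>1$, uniformly for $y\in\bar B$. The constants $a,A$ in (K) are also uniform in the compact smooth family $(\tX_y,\tom)$. Thus $\osc_{\tX_y}\tilde\vp_t\leq C$, and $\tilde\vp_t$ has fibre average zero.
\end{proof}

\begin{proposition}\label{rate}
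Statement (i) of Theorem \ref{main} holds.
\end{proposition}

\begin{proof}
Let $B=\{|z|<1\}\Subset Y^\circ$ and $\zeta=1-|z|^2$. For $0<\eta\leq1$ and $T>2$, consider
\[Q=\log(1+e^{-t}\Tr\,\alpha_0)-A\tilde\vp_t+2\log\zeta+\eta\psi\]
on $(X^*\cap f^{-1}(B))\times[2,T]$. By \eqref{trace} and Lemma \ref{average}, $Q$ is upper semicontinuous and tends to $-\infty$ at the spatial boundary. So it attains a maximum. If this happens at $t=2$, the maximum is at most $C$.

Suppose it happens at a later time. All terms of $Q$ except $Ae^t\Phi_t$ are smooth. So at the maximum point, $\Phi_t$ is touched from above, at that and earlier times, by the smooth function $P$ whose substitution for $\Phi_t$ makes $Q$ constant. Lemma \ref{average} gives $\ddbar P\geq-C\chi$ and $\p_tP\leq C$ at this point, and hence $\square P\leq C$ by \eqref{trace}. With $P$ in place of $\Phi_t$, we have there
\begin{align*}
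\square\log(1+e^{-t}\Tr\,\alpha_0)&\leq C\,\Tr\,\alpha_0, &\square\tilde\vp_t&\geq\Tr\,\omega_0-Ce^t,\\
\square\log\zeta&\leq C\zeta^{-2}, &\square\psi&\leq\Tr\,\alpha_0.
\end{align*}
For a large $A$, independent of $T$ and $\eta$, this yields $0\leq-\Tr\,\alpha_0+Ce^t\zeta^{-2}$. Thus $\zeta^2e^{-t}\Tr\,\alpha_0\leq C$ at the maximum point, and again $Q\leq C$.

Letting $\eta\to0$ and $T\to\infty$ gives $\omega_t\geq C^{-1}e^{-t}\omega_0$ over $\{|z|\leq\frac12\}$. Together with \eqref{trace}, this is the lower bound. On a compact subset of $X^\circ$ we have $\omega_t^n\leq Ce^{-rt}\Omega\leq C\hat\omega_t^n$, which gives the upper bound.
\end{proof}

\section{Convergence of Potentials and Metrics}\label{sec:conv}

\begin{proposition}\label{potential}
For each compact $K\subset Y^\circ$, we have $\vp_t\to\vp_\can$ uniformly over $K$. The current $\omega_\can$ is a smooth K\"ahler metric on $Y^\circ$.
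\end{proposition}

\begin{proof}
Over compact subsets of $Y^\circ$, Proposition \ref{rate} gives
\[\omega_t\wedge\chi^{m-1}\wedge\omega_0^r\leq Ce^{rt}\omega_t^n\leq C\Omega.\]
Pushing this forward and using Lemma \ref{average}, we see that $\ddbar\Phi_t$ is locally uniformly bounded. So $\{\Phi_t\}_{t\geq2}$ is precompact in $C^0_\loc(Y^\circ)$. Let $\mathcal L$ be its set of limit points as $t\to\infty$. Its elements are uniformly bounded $\omega_Y$-psh functions. By Lemma \ref{average}, it suffices to prove $\mathcal L=\{\vp_\can\}$.

Let $\Phi_{t_k}\to u\in\mathcal L$ and $\omega_u=\omega_Y+\ddbar u$. Put $\omega_t'=(1-e^{-t})\omega_u+e^{-t}\omega_0$. For $\zeta\in C_c^\infty(Y^\circ)$,
\[\int\zeta\,(\omega_t^n-\omega_t'^{\,n})=\sum_{j=0}^{n-1}\int\big(\vp_t-(1-e^{-t})u\big)\ddbar\zeta\wedge\omega_t^j\wedge\omega_t'^{\,n-1-j}.\]
Since $\pm\ddbar\zeta\leq C\hat\omega_t$, this is $o(e^{-rt})$ along $t_k$. Expanding $\omega_t'^{\,n}$, we conclude that $f_*\mu_{t_k}\to\omega_u^m/\int_Y\omega_Y^m$ weakly on $Y^\circ$.

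Let $A=\sup_{u\in\mathcal L}\sup_{Y^\circ}(\vp_\can-u)$ and fix $h\in(0,1]$. After passing to a subsequence, $\Phi_{t_k-h}\to u'\in\mathcal L$, and $u'\geq\vp_\can-A$. By \eqref{taylor} and \eqref{base},
\[\omega_u^m\leq e^{u-\vp_\can+(u-u')/h+Ch}\,\omega_\can^m\leq e^{(1+1/h)(u+c-\vp_\can)}\,\omega_\can^m,\qquad c=\frac{A+Ch^2}{1+h}.\]
On $U=\{u+c<\vp_\can\}$, the comparison principle on a resolution of $Y$ gives $\int_U\omega_\can^m\leq\int_U\omega_u^m$. So $U$ has measure zero, and $\vp_\can-u\leq c$ on $Y^\circ$. Taking the supremum over $u$ gives $A\leq c$, that is, $A\leq Ch$. Hence $A\leq0$.

On the other hand, by Jensen's inequality $a(t)=\int(\vp_t-\vp_\can)\,d\mu_\infty$ satisfies
\[a'+a=\int\log\frac{d\mu_t}{d\mu_\infty}\,d\mu_\infty\leq\log\mu_t(X^*)\leq Ce^{-t}.\]
Thus $\int(u-\vp_\can)\,d\mu_\infty\leq0$ for each $u\in\mathcal L$, which forces $u=\vp_\can$.

In particular $\ddbar\vp_\can$ is locally bounded on $Y^\circ$. So \eqref{base} is locally uniformly elliptic with H\"older continuous right side. Smoothness follows from the Evans-Krylov-Caffarelli theory \cite{WaY} and the Schauder estimates.
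\end{proof}

The next lemma is a global version of this result which also covers the regularized flows. Letting $\ve\to0$ in it proves (ii) of Theorem \ref{main}.

\begin{lemma}\label{uniform}
We have
\[\lim_{T\to\infty}\ \limsup_{\ve\to0}\ \sup_{\tX\times[T,T+1]}\big(|\vp_t^\ve-\vp_\can|+|\dot\vp_t^\ve|\big)=0.\]
\end{lemma}

\begin{proof}
By \eqref{taylor}, it suffices to treat the first term. Suppose the claim fails. By \eqref{approx} and Proposition \ref{potential}, we can choose $t_k\to\infty$ and $\ve_k\to0$ such that $u_k=\vp^{\ve_k}_{t_k}$ tends to $\vp_\can$ in $L^1(\tX)$, but not uniformly. Since $\vp_\can$ is continuous, Hartogs' lemma gives $\limsup_k\sup(u_k-\vp_\can)\leq0$.

For the lower bound, fix $\eta\in(0,1)$. Put $\theta_k=\hat\omega_{t_k}^{\ve_k}$, and let $\mathrm{MA}(u)=(\theta_k+\ddbar u)^n/\int\theta_k^n$. By Lemma \ref{zero}, $\mathrm{MA}(u_k)\leq C_1\Omega_{\ve_k}$. The volume of $U_k=\{u_k<\vp_\can-\eta\}$ tends to zero. So for large $k$ we can use (K) to solve
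\[\mathrm{MA}(g_k)=(2C_1\eta^{-n}\mathbf 1_{U_k}+c_k)\,\Omega_{\ve_k},\qquad\sup g_k=0,\]
where $c_k>0$ is a normalizing constant. For a fixed $p'\in(1,p)$, the first summand tends to zero in $L^{p'}$. Hence $|g_k|\leq C$ for large $k$, with $C$ independent of $\eta$. Let
\[w_k=(1-\eta)(1-e^{-t_k})\vp_\can+\eta g_k-(1+2\sup|\vp_\can|)\eta.\]
This function is $\theta_k$-psh, and $\mathrm{MA}(w_k)\geq\eta^n\mathrm{MA}(g_k)$. For large $k$, the set $W=\{u_k<w_k\}$ lies in $U_k$. The comparison principle gives $2C_1\Omega_{\ve_k}(W)\leq C_1\Omega_{\ve_k}(W)$. So $u_k\geq w_k$ almost everywhere, and hence everywhere. Thus $u_k\geq\vp_\can-C\eta$ for large $k$. As $\eta$ is arbitrary, $u_k\to\vp_\can$ uniformly, a contradiction.
\end{proof}

We turn to the metrics. On $X^\circ$, the dual of $\omega_t$ restricts to a Hermitian metric on the subbundle $f^*T^*Y^\circ$. Let $H_t$ be the positive endomorphism which represents it with respect to the dual of $\omega_\can$. Then $\Tr\,H_t=\Tr_{\omega_t}\omega_\can$. By \eqref{trace}, $H_t$ is uniformly bounded over compact subsets of $Y^\circ$.

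\begin{lemma}\label{sharp}
As $t\to\infty$, $H_t\to\mathrm{Id}$ in $\mu_\infty$-measure. Moreover, $H_t\leq(1+o(1))\mathrm{Id}$ uniformly over compact subsets of $Y^\circ$.
\end{lemma}

\begin{proof}
Let $\omega_t^{\mathrm h}$ be the restriction of $\omega_t$ to the $\omega_0$-orthogonal complement of the fibres in $TX^\circ$. It dominates the quotient metric on $f^*TY^\circ$, so $\Tr_{\omega_\can}\omega_t^{\mathrm h}\geq\Tr\,H_t^{-1}$. Let $\beta\in C_c^\infty(X^\circ)$ with $0\leq\beta\leq1$. Since $\omega_t\to\omega_\can$ as currents,
\[\int\beta\,\Tr_{\omega_\can}\omega_t^{\mathrm h}\,d\mu_\infty\to m\int\beta\,d\mu_\infty.\]
Since the potentials are bounded,
\[\int\Tr\,H_t\,d\mu_t=nV^{-1}e^{rt}\int\chi\wedge\hat\omega_t^{n-1}\to m.\]
By (ii), $d\mu_t/d\mu_\infty\to1$ uniformly. Therefore
\[\limsup_{t\to\infty}\int\beta\,(\Tr\,H_t+\Tr\,H_t^{-1}-2m)\,d\mu_\infty\leq m\Big(1-\int\beta\,d\mu_\infty\Big).\]
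The expression in parentheses on the left is nonnegative and vanishes only at $H_t=\mathrm{Id}$. Letting $\beta$ increase to $1$ proves the first claim.

Now take a coordinate ball $B\Subset Y^\circ$, a nonzero holomorphic linear function $h$ on $B$, and $\zeta\in C_c^\infty(B)$ with $0\leq\zeta\leq1$. The function
\[P=\zeta^2\,|\p h|^2_{\omega_t}\big/|\p h|^2_{\omega_\can}\]
is bounded on $X^*\times[2,\infty)$, and $\zeta\geq C^{-1}$ wherever $P>\frac12$. Since $\square\log|\p h|^2_{\omega_t}\leq1$, it follows from \eqref{trace} that $\square\log P\leq C_1$ on $\{P>\frac12\}$. So $w=(\log P-C_1(t-T))_+$ is a bounded subsolution on $X^*\times[T,T+\tau]$. By the first claim, $\|w(\cdot,T)\|_{L^2}\to0$ as $T\to\infty$. Lemma \ref{mean}(b) gives $\limsup_{t\to\infty}\sup\log P\leq C_1\tau$ for every $\tau\in(0,1]$. Letting $h$ run through finer and finer finite nets of unit covectors proves the second claim.
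\end{proof}

\begin{proposition}\label{metric}
Statement (iii) of Theorem \ref{main} holds.
\end{proposition}

\begin{proof}
Let $t_k\to\infty$ and $x_k\to x\in X^\circ$, and put $y_k=f(x_k)$, $y=f(x)$. Choose holomorphic coordinates $(z,\xi)$ near $x$ in which $f=z$. As in \cite{TZ}, stretch the base by $\lambda_k(Z,\xi)=(y_k+e^{-t_k/2}Z,\xi)$. By Proposition \ref{rate}, the metrics
\[e^{t_k}\lambda_k^*\omega_{t_k+e^{-t_k}s},\qquad s\in[-1,0],\]
are uniformly equivalent to the Euclidean metric on a fixed polydisc. They solve $\p_s\omega=-\Ric(\omega)-e^{-t_k}\omega$. By the interior estimates for the K\"ahler-Ricci flow \cite{ShW}, $g_k=e^{t_k}\lambda_k^*\omega_{t_k}$ is bounded in $C^\infty_\loc$.

We first identify the limit along the fibres. Write $\Omega=\Omega_y\wedge f_*\Omega$, where $\Omega_y$ is a probability measure on the fibre. The identity $\binom nm\omega_t^r\wedge\omega_\can^m=(\det H_t)\,\omega_t^n$ reads
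\begin{equation}\label{fibre}
(\omega_0+\ddbar\tilde\vp_t)^r\big|_{X_y^*}=(\det H_t)\,e^{\dot\vp_t+\vp_t-\vp_\can}\,V_f\,\Omega_y.
\end{equation}
The estimates above hold near every point of $X_y^*$. So the restrictions of $\tilde\vp_{t_k}$ to $X^*_{y_k}$ subconverge locally smoothly to a bounded $\omega_0$-psh function $\rho$ on $X_y^*$, with $\int\rho\,\omega_0^r=0$. By (ii), Lemma \ref{sharp} and \eqref{fibre}, we have $(\omega_0+\ddbar\rho)^r\leq V_f\Omega_y$. Both sides have mass $V_f$, so they are equal. By uniqueness, $\rho$ is the potential $\rho_y$ of average zero, and the whole sequence converges. This proves the second assertion of (iii). Moreover, \eqref{fibre} now gives $\det H_{t_k}(x_k)\to1$. With Lemma \ref{sharp}, this implies $H_{t_k}(x_k)\to\mathrm{Id}$.

The same argument applies with $y_k+e^{-t_k/2}Z$ in place of $y_k$. Hence $\tilde\vp_{t_k}\circ\lambda_k$ converges pointwise and boundedly to $\rho_y(\xi)$, which does not depend on $Z$. The mixed components
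\[(g_k)_{Z\bar\xi}=\p_Z\p_{\bar\xi}(\tilde\vp_{t_k}\circ\lambda_k)+O(e^{-t_k/2})\]
therefore tend to zero as distributions, and so also locally smoothly. The $Z$-block of $g_k^{-1}$ at $\lambda_k^{-1}(x_k)$ tends to $\omega_\can(y)^{-1}$. It follows that the $Z$-block of $g_k$ tends to $\omega_\can(y)$. Undoing the stretching gives $\omega_{t_k}(x_k)\to f^*\omega_\can(x)$.
\end{proof}

\section{A Gradient Estimate across the Singular Set}\label{sec:grad}

The results so far leave open the possibility that short cuts form near $X\setminus X^\circ$. We exclude this by showing that a function which is almost $1$-Lipschitz in the $L^2$ sense is close to one which is almost $1$-Lipschitz on all of $X^*$.

\begin{proposition}\label{lipschitz}
There is $T_0$ with the following property. For all $T\geq T_0$, $\tau\in(0,1]$ and $u_0\in C^\infty(\tX)$, there is $u_1\in C^\infty(X^*)$ such that
\begin{align}
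\sup_{X^*}|\nabla u_1|_{\omega_{T+\tau}}&\leq e^{\tau/2}\Big(1+C_\tau\big\|(|\nabla u_0|_{\omega_T}-1)_+\big\|_{L^2(\mu_T)}\Big),\label{lip1}\\
\int(u_1-u_0)^2\,\Omega&\leq C\tau\int|\nabla u_0|_{\omega_T}^2\,d\mu_T.\label{lip2}
\end{align}
The constants are independent of $T$ and $u_0$, and $C$ is independent of $\tau$.
\end{proposition}

\begin{proof}
Solve $\square u^\ve=0$ along $\omega_t^\ve$ on $\tX\times[T,T+1]$, with $u^\ve(T)=u_0$. Then $|u^\ve|\leq\sup|u_0|$. By \eqref{approx} and the local Schauder estimates, a subsequence converges in $C^\infty_\loc(X^*\times[T,T+1])$ to a solution $u$ along $\omega_t$. We will show that $u_1=u(T+\tau)$ has the required properties. For any of these solutions, write
\[N=|\nabla u|^2,\qquad A=|\nabla\nabla u|,\qquad B=|\nabla\bar\nabla u|,\]
where $\nabla\nabla u$ and $\nabla\bar\nabla u$ are the $(2,0)$ and $(1,1)$ parts of the Hessian. Then
\begin{equation}\label{kato}
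|\nabla N|^2\leq N(A+B)^2.
\end{equation}
In Steps 1 and 2 we work with the smooth flows and drop the superscript.

\vspace{0.05in}
\emph{Step 1: the complex Hessian.} Put $c_t=(e^t-1)^{-1}$ and $g=\dot\vp_t-c_t\vp_t$. Since $\p_t\hat\omega_t\leq e^{-t}\chi\leq c_t\hat\omega_t$, we have
\[\p_t\omega_t\leq c_t\omega_t+\ddbar g.\]
By Lemmas \ref{zero} and \ref{uniform}, there is $T_0\geq2$ such that for each $T\geq T_0$ we have $|g|\leq\frac12$ on $\tX\times[T,T+1]$ once $\ve$ is small. Let
\[\mathcal E(t)=\int N\,d\mu_t=nV^{-1}e^{rt}\int\sqrt{-1}\p u\wedge\bar\p u\wedge\omega_t^{n-1}.\]
Integration by parts gives $\int B^2d\mu_t=\int(\Delta u)^2d\mu_t$, and
\begin{align*}
n(n-1)\int\sqrt{-1}\p u\wedge\bar\p u\wedge\ddbar g\wedge\omega_t^{n-2}&=-n(n-1)\int g\,(\ddbar u)^2\wedge\omega_t^{n-2}\\
&=\int g\,(B^2-(\Delta u)^2)\,\omega_t^n.
\end{align*}
Consequently
\[\mathcal E'\leq C\mathcal E-2\int(\Delta u)^2d\mu_t+\int g\,(B^2-(\Delta u)^2)\,d\mu_t\leq C\mathcal E-\int B^2d\mu_t,\]
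and so
\begin{equation}\label{energy}
\sup_{[T,T+1]}\mathcal E+\int_T^{T+1}\!\!\int B^2\,d\mu_t\,dt\leq C\mathcal E(T).
\end{equation}
By Lemma \ref{error}, $\mathcal E(T)$ converges as $\ve\to0$ to the corresponding finite integral for the weak flow. By Fatou's lemma, \eqref{energy} holds for the weak flow as well. Since $|\p_tu|^2\leq nB^2$, this proves \eqref{lip2}.

\vspace{0.05in}
\emph{Step 2: the full Hessian.} The Bochner formula along \eqref{twisted} gives
\begin{equation}\label{bochner}
\square N\leq-A^2-B^2+(1+b_\ve)N.
\end{equation}
We have no control on $\int b_\ve N$, so we truncate. For $L\geq1$, put $s=N/L$ and $\Psi=L\log(1+s)$. By \eqref{kato} and \eqref{bochner},
\begin{align*}
\square\Psi&\leq\frac{-(1+s)(A^2+B^2)+s(A+B)^2}{(1+s)^2}+\frac{(1+b_\ve)N}{1+s}\\
&=\frac{-A^2-B^2+2sAB}{(1+s)^2}+\frac{(1+b_\ve)N}{1+s}\\
&\leq-\frac{A^2}{2(1+s)^2}+2B^2+N+Lb_\ve.
\end{align*}
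We integrate this, using $0\leq\Psi\leq N$, $\p_t\mu_t\leq C\mu_t$ and \eqref{energy}. The result is
\[\int_T^{T+1}\!\!\int\frac{A^2}{(1+N/L)^2}\,d\mu_t\,dt\leq C\mathcal E(T)+2L\int_T^{T+1}\!\!\int b_\ve\,d\mu_t\,dt,\]
with $C$ independent of $L$. First let $\ve\to0$, which removes the last term by Lemma \ref{error}. Then let $L\to\infty$. We conclude that along the weak flow,
\begin{equation}\label{hessian}
\int_T^{T+1}\!\!\int_{X^*}(N+A^2+B^2)\,d\mu_t\,dt<\infty.
\end{equation}

\vspace{0.05in}
\emph{Step 3: the pointwise bound.} Along the weak flow, \eqref{bochner} holds on $X^*$ without the term $b_\ve$. By \eqref{kato} and $(A+B)^2\leq2(A^2+B^2)$, this gives $\square\sqrt N\leq\frac12\sqrt N$ weakly. So
\[w=\big(e^{-(t-T)/2}\sqrt N-1\big)_+\]
is a locally Lipschitz subsolution of the heat equation. We have $|\nabla w|\leq\frac12(A+B)$, so $w$ and $|\nabla w|$ lie in $L^2$ by \eqref{hessian}. Now Lemma \ref{mean}(b) gives \eqref{lip1}.
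\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Statements (i)--(iii) have been proved, and it remains to compare the distances. Lifts of Lipschitz functions were used for this purpose by Fong-Liu \cite{FL} in the smooth case, where they are obtained from the structure of the limit space. Here they come from Proposition \ref{lipschitz}.

\begin{lemma}\label{distance}
As $t\to\infty$, $d_t(x,x')\to d_\can(f(x),f(x'))$ uniformly for $x,x'$ in compact subsets of $X^\circ$.
\end{lemma}

\begin{proof}
By (i), the functions $d_t$ are locally uniformly Lipschitz on $X^\circ\times X^\circ$. So it suffices to fix $x$ and $x'$. Put $d=d_\can(f(x),f(x'))$.

The map $X^\circ\to Y^\circ$ is a surjective submersion with connected fibres. Every piecewise smooth path from $f(x)$ to $f(x')$ can be lifted by local sections, and the pieces can be joined inside fibres to form a path from $x$ to $x'$. By (iii), the length of this path converges to the $\omega_\can$-length of the original one. Hence $\limsup d_t(x,x')\leq d$.

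For the lower bound, fix coordinate balls $U,U'\Subset X^\circ$ centred at $x,x'$. Below, $C'$ denotes constants which may depend on these choices, but not on $\tau$ or $T$. Let $\tau\in(0,1)$, and choose $\delta\in(0,\tau)$ with $C_\tau\delta\leq\tau$. The function $v=\min\{d_\can(f(x),\cdot),d\}$ is bounded and $1$-Lipschitz on $Y^\circ$. Multiply it by a cut-off function on $Y^\circ$ with small Dirichlet energy, as in \eqref{cutoff}, and then mollify. This gives $u_0\in C_c^\infty(Y^\circ)$ with
\[|u_0-v|\leq\delta\ \text{ on }f(U\cup U'),\qquad\big\|(|\nabla u_0|_{\omega_\can}-1)_+\big\|_{L^2(\mu_\infty)}<\delta.\]
By \eqref{trace}, (ii) and Lemma \ref{sharp}, the second inequality remains true with $\omega_T,\mu_T$ in place of $\omega_\can,\mu_\infty$, for all large $T$. In particular $\int|\nabla u_0|^2d\mu_T\leq C$. For such $T$, Proposition \ref{lipschitz} gives $u_1$ with
\[\sup_{X^*}|\nabla u_1|_{\omega_{T+\tau}}\leq e^{\tau/2}(1+\tau),\qquad\int_{U\cup U'}(u_1-v)^2\,\Omega\leq C'\tau.\]
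By (i), $u_1-v$ is $C'$-Lipschitz in the coordinates of $U$ and $U'$. So the $L^2$ bound implies $|u_1-v|\leq C'\tau^{1/(2n+2)}$ at $x$ and $x'$. Hence
\[d-C'\tau^{1/(2n+2)}\leq u_1(x')-u_1(x)\leq e^{\tau/2}(1+\tau)\,d_{T+\tau}(x,x').\]
Let $T\to\infty$ and then $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{mean}(a) and the bound on the mass of $\mu_t$, each $(X^*,d_t)$ with $t\geq2$ is totally bounded. So its completion is compact.

Let $\eta\in(0,1)$. Since $\mu_t\leq C\Omega$ and $X^\circ$ has full measure, there is a compact set $Z\subset X^\circ$ such that, for all $t\geq2$, $\mu_t(X^*\setminus Z)$ is smaller than the lower bound in Lemma \ref{mean}(a) for balls of radius $\eta$. Then $Z$ is $\eta$-dense in $(X^*,d_t)$.

Given $y\in Y^\circ$, choose $x\in X_y^*$. Applying Lemma \ref{distance} to $Z\cup\{x\}$ gives $d_\can(y,f(Z))\leq\eta$. So the compact set $f(Z)$ is $\eta$-dense in $(Y^\circ,d_\can)$. As $\eta$ is arbitrary, the completion of $(Y^\circ,d_\can)$ is compact.

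Finally, the distortion of $f:(Z,d_t)\to(f(Z),d_\can)$ tends to zero by Lemma \ref{distance}. The Gromov-Hausdorff distance between the two completions is therefore at most $2\eta+o(1)$. This completes the proof.
\end{proof}

\section{Remarks}\label{sec:remarks}

When $m=0$, the natural object is the unnormalized flow $\p_t\omega_t=-\Ric(\omega_t)$. Nothing collapses, and the argument becomes shorter. Let $\omega_{\textup{CY}}$ be the singular Ricci-flat metric with bounded potential in the class of $\omega_0$, see \cite{EGZ09}. Convergence to it away from the singularities goes back to Song-Yuan \cite{SY}, see also \cite{GLZ}. The global statement is the following.

\begin{theorem}\label{CY}
Let $(X,D)$ be a projective klt pair with $K_X+D\sim_\Q0$, and let $\omega_t$ be the weak unnormalized K\"ahler-Ricci flow. Then the completions of $(X^*,\omega_t)$ converge in the Gromov-Hausdorff sense to the completion of $(X^*,\omega_{\textup{CY}})$, which is compact.
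\end{theorem}

\begin{proof}
Scale $\Omega$ to have mass one, and put $V=\int\omega_0^n$. The equation is
\[(\omega_0+\ddbar\vp_t)^n=Ve^{\dot\vp_t}\Omega,\]
and we set $\mu_t=e^{\dot\vp_t}\Omega$. Regularize with $\hat\omega^\ve=\omega_0+\ve\tom$, scaling $\Omega_\ve$ so that $V\int\Omega_\ve=\int(\hat\omega^\ve)^n$. The stationary solutions, normalized to have supremum zero, are uniformly bounded by (K). So the maximum principle gives $|\vp_t^\ve|\leq C$. Now $S=-\ddot\vp_t^\ve$ satisfies $\square S\geq S^2/n$, so $\ddot\vp_t^\ve\leq n/t$. Difference quotients with step $\sqrt t/2$ then give
\[|\dot\vp_t^\ve|\leq Ct^{-1/2}\qquad(t\geq1).\]
These estimates replace Lemmas \ref{zero} and \ref{uniform}. Lemmas \ref{error}, \ref{schwarz} and \ref{mean} and Proposition \ref{lipschitz} hold with the same proofs, once the factors $e^{rt}$ and the terms coming from the normalization are omitted. In particular $c_t=0$.

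Lemma \ref{schwarz} now gives $\omega_t\geq C^{-1}\omega_0$ for all $t\geq2$. By the volume bound and \cite{ShW}, $\vp_t$ is bounded in $C^\infty_\loc(X^*)$. Each limit point is a bounded solution of the stationary equation. By uniqueness, $\omega_t\to\omega_{\textup{CY}}$ in $C^\infty_\loc(X^*)$. Section \ref{sec:proof} applies with $X^\circ=Y^\circ=X^*$, $f$ the identity, and $\omega_{\textup{CY}}$ in place of $\omega_\can$.
\end{proof}

Theorem \ref{main} shows in particular that the completion of $(Y^\circ,d_\can)$ does not depend on the choice of $Y^\circ$. By \eqref{trace} we have $\omega_\can\geq C^{-1}\omega_Y$, so this completion maps continuously onto $Y$. For smooth $X$ and $D=0$, this map is a homeomorphism \cite{Sz}, and the convergence $\omega_t\to f^*\omega_\can$ in (iii) is locally smooth \cite{HLT}. We do not prove either of these two statements for general klt pairs.

\end{document}
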